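\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\io}{\int_{\Omega}}
\newcommand{\na}{\nabla}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\hb}{\overline{h}}
\newcommand{\Tmax}{T_{max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2][]{\|#2\|_{#1}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\title{Finite time rupture of many solutions to the two-dimensional thin film equation with van der Waals forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
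\noindent This paper deals with a class of thin film equations containing the van der Waals model
\[
 h_t=\na\cdot\big(h^3\,\na(-\Delta h+h^{-3})\big)
\]
on two-dimensional flat tori, for smooth positive initial data without any symmetry. It is proved that
\begin{itemize}
\item solutions which stay away from zero are global and converge to a steady state,
\item the film ruptures in finite time if its energy lies below an explicit multiple of that of the flat film (in the model above, the factor is $\frac{32}{27}$), and such data are dense with respect to the $H^1$-norm,
\item if the flat film is linearly unstable, then generic initial data lead to rupture in finite or infinite time, and some arbitrarily small smooth perturbations of the flat film rupture in finite time.
\end{itemize}

\noindent\textbf{Keywords:} thin film equation; van der Waals forces; rupture; energy functional; generic behaviour\\
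\noindent\textbf{Math Subject Classification (2020):} 35B44, 35K65, 35K35, 35B40, 76A20
\end{abstract}

\section{Introduction}

Surface tension flattens a liquid film on a solid substrate, while van der Waals forces drive liquid out of those regions which are already thin. In the lubrication approximation, the thickness $h$ of the film obeys
\begin{equation}\label{eq:model}
 h_t=\na\cdot\big(h^3\,\na(-\Delta h+h^{-3})\big)
\end{equation}
(see \cite{williams_davis,oron_davis_bankoff}). Does the film really tear, in the sense that $h$ approaches zero? Does this take only finite time, although the mobility $h^3$ vanishes in the process? And is it the exception or the rule? Films on a surface depend on two space variables, and this is the setting we study. It poses a difficulty that is absent in one dimension: the energy controls neither the maximum nor the modulus of continuity of $h$. Even if a solution is known to break down, it is thus not clear that rupture is the cause.\\

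We first summarize what is known about \eqref{eq:model} and related problems.

\textbf{Formal and numerical studies} give a detailed picture. Sufficiently thin flat films are linearly unstable (\cite{vrij}), and simulations show rupture in finite time (\cite{williams_davis}). Self-similar rupture profiles were computed in \cite{zhang_lister}. According to \cite{witelski_bernoff}, rupture along a line is unstable and rupture at a point is what should be expected, so that the two-dimensional dynamics is not described by the one-dimensional equation.

\textbf{In one space dimension}, finite time rupture under van der Waals forces has been proved by Chou and Kwong \cite{chou_kwong}. This is the closest precedent of the present work. Stability and energy levels of periodic steady states were analysed in \cite{laugesen_pugh_stab,laugesen_pugh_energy}. Without intermolecular forces, solutions stay positive if the mobility is $h^n$ with $n\ge4$ (\cite{bernis_friedman}), whereas rupture can occur for small $n$ (\cite{bbd,rupture26}). For equations whose destabilizing term dominates at large $h$, negative energy is known to cause blow-up for certain exponents (\cite{bertozzi_pugh,cpt}).

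\textbf{In two dimensions}, steady states have been studied, including singular ones that vanish at a point (\cite{jiang_ni}). For the Cahn--Hilliard equation with a bounded nondegenerate mobility, uniqueness and propagation of regularity were obtained only recently (\cite{cggg}). We are not aware of any proof of rupture for solutions of \eqref{eq:model} that genuinely depend on both variables.

Our approach comes from \textbf{Keller--Segel systems}. There, unbounded solutions can be detected by bounding an energy functional from below on the set of steady states and then starting beneath this bound (\cite{horstmann_wang,win_volumefilling}). Lankeit \cite{lankeit} carried this out for a quasilinear parabolic-elliptic system and reached arbitrarily low energies by small, strongly localized modifications of given data. Finiteness of the blow-up time follows if the dissipation dominates a superlinear power of the energy, an idea of Winkler \cite{win_buhigherdim}. We transfer this programme to \eqref{eq:model}, with holes taking the place of peaks. In \cite{lankeit,win_volumefilling,win_buhigherdim} the decisive estimates use radial symmetry. Here they are replaced by two testing procedures that need none.\\

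\textbf{Results.}
Let $\Om=\R^2/\Lambda$ for an arbitrary lattice $\Lambda$, and let $k\ge3$. We consider
\begin{equation}\label{eq:system}
 h_t=\na\cdot(f(h)\na p),\qquad p=-\Delta h+h^{-k}\qquad\text{in }\Om\times(0,\Tmax),\qquad h(\cdot,0)=h_0,
\end{equation}
where $f\in C^\infty((0,\infty))$ satisfies, with some $c_f,C_f>0$,
\begin{equation}\label{condf}
 c_f\min\{s^3,1\}\le f(s)\le C_f\max\{s^3,1\},\qquad s|f'(s)|\le C_ff(s)\qquad\text{for all }s>0.
\end{equation}
This covers $f(s)=s^n$ with $0\le n\le3$ and the slip law $f(s)=s^3+bs^2$ with $b>0$. It also covers both non-retarded ($k=3$) and retarded ($k=4$) van der Waals forces. We fix a mean thickness $\hb>0$ and take initial data from
\[
 \calP:=\Big\{h_0\in C^\infty(\Om)\ \Big|\ h_0>0,\ \io h_0=\hb\,|\Om|\Big\},
\]
endowed with the $C^\infty$-topology. Each $h_0\in\calP$ has a unique maximal smooth positive solution (Lemma \ref{lem:locex}). We say that it \emph{ruptures} if
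\[
 \inf_{\Om\times[0,\Tmax)}h=0,
\]
and that it \emph{ruptures in finite time} if, in addition, $\Tmax<\infty$. A \emph{steady state} is an element of $\calP$ for which $p$ is constant.

The first theorem shows that no singularity can form without rupture.

\begin{theorem}\label{thm:regular}
Let $h_0\in\calP$. If the solution of \eqref{eq:system} does not rupture, then $\Tmax=\infty$, and $h(\cdot,t)$ converges in $C^\infty(\Om)$ to a steady state as $t\to\infty$.
\end{theorem}

The energy functional associated with \eqref{eq:system} and its dissipation rate are
\begin{equation}\label{defF}
 \calF(h):=\frac12\io|\na h|^2-\frac1{k-1}\io h^{1-k},\qquad \calD(h):=\io f(h)|\na p|^2 .
\end{equation}
The flat film has the negative energy $\calF(\hb)=-\frac{|\Om|}{k-1}\hb^{1-k}$. Our main result states that a moderately lower energy already enforces rupture.

\begin{theorem}\label{thm:rupture}
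If $h_0\in\calP$ satisfies
\begin{equation}\label{defFstar}
 \calF(h_0)<\calF_*:=\frac12\Big(1+\frac1k\Big)^k\calF(\hb),
\end{equation}
then the solution of \eqref{eq:system} ruptures in finite time. More precisely, there is $C=C(\Om,f,k,\hb)>0$ such that whenever $\eps\in(0,1)$ and $\calF(h_0)\le(1-\eps)^{1-k}\calF_*$, we have
\[
 \Tmax\le C\eps^{-2}|\calF(h_0)|^{-\frac1{12}}.
\]
\end{theorem}

\begin{remark}
For \eqref{eq:model}, condition \eqref{defFstar} reads $\calF(h_0)<\frac{32}{27}\calF(\hb)$. The mean value of $(1+\frac13\cos s)^{-2}$ is $\frac{27}{16\sqrt2}$. Hence \eqref{defFstar} holds for $h_0(x)=\hb(1+\frac13\cos(\xi\cdot x))$ if $\xi\ne0$ is a wave vector of $\Om$ with $|\xi|^2\hb^4\le\frac18$. It then also holds for all elements of $\calP$ that are close to $h_0$ in $C^1(\Om)$.
\end{remark}

Such data can be found near every film, even near a linearly stable one.

\begin{theorem}\label{thm:dense}
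For every $h_0\in\calP$ there are $h_\eta\in\calP$, defined for all small $\eta>0$, such that $\norm[H^1(\Om)]{h_\eta-h_0}\to0$ as $\eta\searrow0$ and such that the solution emanating from $h_\eta$ ruptures at a finite time $T_\eta$, where $T_\eta\to0$ as $\eta\searrow0$.
\end{theorem}

Finally, let $\xi$ be a shortest nonzero vector with $\xi\cdot\Lambda\subset2\pi\mathbb Z$, so that $|\xi|^2$ is the first positive eigenvalue of $-\Delta$ on $\Om$. The flat film is linearly unstable precisely if
\begin{equation}\label{spinodal}
 |\xi|^2<k\,\hb^{-k-1}.
\end{equation}
In this case rupture is typical at every energy level. We write $\calP_\xi$ for the set of those $h_0\in\calP$ which depend on $\xi\cdot x$ only.

\begin{theorem}\label{thm:generic}
Assume \eqref{spinodal}.
\begin{itemize}
\item[(i)] For all $h_0$ outside a meagre subset of $\calP$, the solution of \eqref{eq:system} ruptures.
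\item[(ii)] For all $h_0$ outside a meagre subset of $\calP_\xi$, it ruptures in finite time.
\end{itemize}
In particular, every $C^\infty$-neighbourhood of the flat film contains initial data that rupture in finite time.
\end{theorem}

If $|\xi|^2>k\hb^{-k-1}$, the flat film attracts a neighbourhood of itself by the principle of linearized stability (\cite[Chapter 9]{lunardi}). The threshold in \eqref{spinodal} is therefore sharp. For data in (i) whose energy never falls below $\calF_*$, we do not decide whether the time of rupture is finite.

\section{Local existence and regularity in the absence of rupture}

Throughout, $\norm{\cdot}$ denotes the norm of $L^2(\Om)$, and the constants $c,C>0$ may change from line to line. We start from the standard local theory.

\begin{lemma}\label{lem:locex}
For every $h_0\in\calP$ there are $\Tmax\in(0,\infty]$ and a unique positive solution $h\in C^\infty(\Om\times[0,\Tmax))$ of \eqref{eq:system} that has no smooth positive continuation. If $T<\Tmax$, all data near $h_0$ in $\calP$ yield solutions on $[0,T]$, and these depend continuously on the data in $C^\infty(\Om\times[0,T])$.

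Moreover, let $\varphi\in C^\infty(\Om)$ have mean zero, and let $h^s$ be the solution emanating from $h_0+s\varphi$. As $s\to0$, the quotient $(h^s-h)/s$ converges in $C^\infty(\Om\times[0,T])$ to the solution of
\begin{equation}\label{eq:lin}
 z_t=\na\cdot\Big(f(h)\na\big(-\Delta z-kh^{-k-1}z\big)+f'(h)z\na p\Big),\qquad z(\cdot,0)=\varphi.
\end{equation}
\end{lemma}
\begin{proof}
Near any positive function, \eqref{eq:system} is a uniformly parabolic quasilinear equation with smooth coefficients and principal part $f(h)\Delta^2$ on a closed manifold. For such equations, short-time existence, uniqueness and continuous dependence in $C^\infty$ are proved in \cite{mantegazza_martinazzi}; see also \cite[Chapter 8]{lunardi}. The quotients $(h^s-h)/s$ solve linear parabolic equations whose coefficients converge in $C^\infty$ to those of \eqref{eq:lin}, which gives the last claim.
\end{proof}

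From now on, we abbreviate $\calF(t):=\calF(h(\cdot,t))$ and $\calD(t):=\calD(h(\cdot,t))$ along solutions.

\begin{lemma}\label{lem:energy}
For all $t\in[0,\Tmax)$ we have $h(\cdot,t)\in\calP$ and $\calF'(t)=-\calD(t)$.
\end{lemma}
\begin{proof}
The equation is in divergence form, and $\calF'=\io ph_t=-\io f(h)|\na p|^2$.
\end{proof}

A positive lower bound for $h$ turns the energy identity into a bound in $H^1(\Om)$, which just fails to control $\sup h$ and hence the mobility. We avoid the need for such control by keeping $f(h)$ as a weight in all terms of highest order.

\begin{lemma}\label{lem:H2}
Let $h_0\in\calP$ and $\delta>0$. There is $C>0$ such that, whenever $0\le t_0<t_1\le\Tmax$ and $h\ge\delta$ in $\Om\times[t_0,t_1)$,
\[
 \int_{t_0}^{t_1}\calD\le C\qquad\text{and}\qquad \norm[H^2(\Om)]{h(\cdot,t)}^2\le C(1+\calD(t_0))\quad\text{for all }t\in[t_0,t_1).
\]
\end{lemma}
\begin{proof}
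Since $\io h^{1-k}\le|\Om|\delta^{1-k}$, Lemma \ref{lem:energy} bounds both $\norm{\na h}$ and $\int_{t_0}^{t_1}\calD$. Writing $f$ for $f(h)$, we infer from \eqref{condf} that
\[
 f\ge c,\qquad |f'|\le Cf,\qquad fh^{-2k-2}\le C .
\]
We put
\[
 y:=\io|\Delta h|^2,\qquad I_1:=\io f|\Delta p|^2,\qquad I_2:=\io f|\na h|^2|\na p|^2 .
\]
Ladyzhenskaya's inequality gives $\norm[L^4]{\na h}^2\le C\norm{\na h}\norm{\Delta h}\le Cy^{1/2}$. Together with $|\Delta h^{-k}|\le Ch^{-k-1}(|\Delta h|+|\na h|^2)$, this shows that $\io f|\Delta h^{-k}|^2\le Cy$. By Young's inequality, therefore,
\begin{equation}\label{eq:y1}
 \frac12y'=\io\Delta^2h\,h_t=\io(\Delta h^{-k}-\Delta p)(f\Delta p+f'\na h\cdot\na p)\le-\frac12I_1+CI_2+Cy .
\end{equation}
Two integrations by parts yield
\[
 \io f|D^2p|^2=I_1+\io f'(\na h\cdot\na p)\Delta p-\io f'\,\na h\cdot D^2p\,\na p,
\]
whence $\io f|D^2p|^2\le C(I_1+I_2)$. The field $Z:=f^{1/2}\na p$ thus satisfies $\norm{Z}^2=\calD$ and $\norm{\na Z}^2\le C(I_1+I_2)$. Applying Ladyzhenskaya's inequality to $Z$, we obtain
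\[
 I_2\le\norm[L^4]{\na h}^2\norm[L^4]{Z}^2\le Cy^{1/2}\calD^{1/2}\big(I_1^{1/2}+I_2^{1/2}+\calD^{1/2}\big).
\]
Consequently $I_2\le\eta I_1+C_\eta(1+y)\calD$ for every $\eta>0$, and \eqref{eq:y1} becomes
\begin{equation}\label{eq:y2}
 y'\le C(1+\calD)(1+y).
\end{equation}
In addition,
\[
 y\le\norm{\na h}\norm{\na\Delta h}\le C(\norm{\na p}+\norm{\na h})\le C(1+\calD).
\]
This bounds $y(t_0)$ by $C(1+\calD(t_0))$, and it shows that every subinterval of $[t_0,t_1)$ of length $1$ contains a time at which $y\le C$. The claim follows from Gr\"onwall's inequality, applied to \eqref{eq:y2} on intervals of length at most $1$.
\end{proof}

Once $H^2(\Om)$ has been reached, higher regularity is a matter of interpolation.

\begin{lemma}\label{lem:higher}
If the solution does not rupture, then $\Tmax=\infty$ and $\sup_{t\ge0}\norm[H^s(\Om)]{h(\cdot,t)}<\infty$ for every $s\in\N$.
\end{lemma}
\begin{proof}
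By Lemma \ref{lem:H2}, $h$ is bounded in $H^2(\Om)$, so its values lie in a compact subset of $(0,\infty)$. Let $j\in\N$, $s:=2j+1$ and $y_j:=\norm{\na\Delta^jh}^2$. Then
\[
 \frac12y_j'=-\io f(h)|\na\Delta^{j+1}h|^2+\io\na\Delta^{j+1}h\cdot R_j,\qquad R_j:=\Delta^j\big(f(h)\na h^{-k}\big)-[\Delta^j,f(h)]\na\Delta h .
\]
The commutator is a sum of products of a derivative of $\na f(h)$ and a derivative of $\na h$, whose orders add up to $s$. Moser's product and composition estimates hence give
\[
 \norm{R_j}\le C(1+\norm[L^\infty]{\na h})\norm[H^{s+1}]{h}.
\]
Interpolating with the bound in $H^2(\Om)$, we have
\[
 \norm[L^\infty]{\na h}\le C\norm[H^{5/2}]h\le C\norm[H^{s+2}]h^{\frac1{2s}}\qquad\text{and}\qquad \norm[H^{s+1}]h\le C\norm[H^{s+2}]h^{1-\frac1s}.
\]
These exponents add up to less than $1$, so that Young's and Poincar\'e's inequalities lead to $y_j'+cy_j\le C$. Thus all Sobolev norms are bounded on $[0,\Tmax)$. If $\Tmax$ were finite, $h$ would have a smooth positive limit at $\Tmax$ and could be continued.
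\end{proof}

For convergence we use the \L ojasiewicz--Simon inequality \cite{simon} in the following form.

\begin{lemma}\label{lem:LS}
For every steady state $h_*$ there are $\theta\in(0,\frac12]$, $\sigma>0$ and $C>0$ such that
\[
 |\calF(h)-\calF(h_*)|^{1-\theta}\le C\norm{\na p}\qquad\text{for all }h\in\calP\text{ with }\norm[H^2(\Om)]{h-h_*}<\sigma.
\]
\end{lemma}
\begin{proof}
Let $Y_0$ and $Y_2$ be the spaces of functions with mean zero in $L^2(\Om)$ and $H^2(\Om)$. Consider a functional on $Y_2$ whose gradient is analytic as a map into $Y_0$ and, at a given critical point, has a derivative that is Fredholm of index zero. By \cite[Theorem 2]{feehan_maridakis}, it satisfies such an inequality near this point, with the $Y_0$-norm of the gradient on the right.

The gradient of $z\mapsto\calF(h_*+z)$ is $p-\frac1{|\Om|}\io p$. It is analytic near $0$, because $H^2(\Om)$ is a Banach algebra embedded in $C^0(\Om)$ and $h_*>0$. Its derivative is a compact perturbation of $-\Delta\colon Y_2\to Y_0$. Poincar\'e's inequality completes the proof.
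\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
By Lemmata \ref{lem:H2} and \ref{lem:higher}, there are $t_j\to\infty$ such that $\calD(t_j)\to0$ and $h(\cdot,t_j)\to h_*\in\calP$ in $C^\infty(\Om)$. Then $h_*$ is a steady state and $\calF(t)\searrow\calF(h_*)$. If this limit is attained at a finite time, $h$ is stationary from then on. Otherwise, since $f(h)$ is bounded from above and below,
\[
 -\frac{d}{dt}\big(\calF(t)-\calF(h_*)\big)^\theta\ge c\,\calD(t)^{1/2}\ge c\norm[H^{-1}]{h_t}
\]
as long as $\norm[H^2]{h(\cdot,t)-h_*}<\sigma$. Integration from $t_j$ and interpolation with the bound in $H^5(\Om)$ give
\[
 \norm[H^2]{h(\cdot,t)-h(\cdot,t_j)}\le C\big(\calF(t_j)-\calF(h_*)\big)^{\theta/2}.
\]
For large $j$, the solution therefore never leaves this neighbourhood after time $t_j$, and it converges to $h_*$ in $H^2(\Om)$. By Lemma \ref{lem:higher}, it converges in $C^\infty(\Om)$.
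\end{proof}

\section{The energy functional and rupture in finite time}\label{sec:energy}

This section is about a fixed function $h\in\calP$ and its pressure $p=-\Delta h+h^{-k}$. All constants depend on $\Om$, $f$, $k$ and $\hb$ only. We write
\[
 N:=\io h^{1-k},\qquad X:=\io h^{-k},\qquad N_*:=|\Om|\hb^{1-k},
\]
and let $\psi$ be the solution of $\Delta\psi=h-\hb$ with mean zero. Jensen's and H\"older's inequalities and \eqref{condf} show that
\begin{equation}\label{eq:NX}
 N\ge N_*,\qquad X\ge|\Om|^{-\frac1{k-1}}N^{\frac k{k-1}},\qquad \io\frac1{f(h)}\le C\io(1+h^{-3})\le CX^{\frac3k}.
\end{equation}

The first testing procedure explains the number $\calF_*$. Taking $\eps=0$ in it shows that no steady state has an energy below $\calF_*$.

\begin{lemma}\label{lem:test}
For every $\eps\in[0,1)$,
\[
 \io\na p\cdot\na\psi\ge\eps\hb X+2\Big((1-\eps)^{1-k}\calF_*-\calF(h)\Big).
\]
\end{lemma}
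\begin{proof}
Using $\io|\na h|^2=2\calF(h)+\frac2{k-1}N$, we compute
\[
 \io\na p\cdot\na\psi=\io p\,(\hb-h)=-\io|\na h|^2+\hb X-N=\hb X-\frac{k+1}{k-1}N-2\calF(h).
\]
For $b>0$, the function $s\mapsto\frac{k+1}{k-1}s^{k-1}-bs^k$ on $(0,\infty)$ is maximal at $s=\frac{k+1}{kb}$, where its value is $\frac1{k-1}(1+\frac1k)^kb^{1-k}$. With $s=1/h$ and $b=(1-\eps)\hb$, integration yields
\[
 \frac{k+1}{k-1}N\le(1-\eps)\hb X-2(1-\eps)^{1-k}\calF_*.\qedhere
\]
\end{proof}

To turn this into a lower bound for $\calD$, we have to estimate $\na\psi$, which is large if the liquid gathers in a narrow drop. For $\calF(h)\le0$, interpolation gives $\norm[L^\infty]{\na\psi}\le CN^{1/4}$. In the case of \eqref{eq:model} this only leads to $\calD\ge cN$, and hence to no more than exponential growth of $-\calF$. We will gain a power of $N$ by showing that narrow drops are incompatible with small dissipation.

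The tool is a balance of stresses. Its one-dimensional counterpart for $V(x)=x$ underlies the second moment argument in \cite{bertozzi_pugh}. What matters here is that the capillary and the van der Waals terms appear with the same sign.

\begin{lemma}\label{lem:stress}
For every $V\in C^\infty(\Om;\R^2)$,
\[
 \io\na h\cdot DV\,\na h+\io\Big(\frac12|\na h|^2+\frac k{k-1}h^{1-k}\Big)\dv V=\frac12\io h^2\Delta\dv V-\io hV\cdot\na p .
\]
\end{lemma}
\begin{proof}
We have $-\io hV\cdot\na p=\io p\,(V\cdot\na h+h\dv V)$. Now add the three identities
\begin{align*}
 -\io\Delta h\,(V\cdot\na h)&=\io\na h\cdot DV\,\na h-\frac12\io|\na h|^2\dv V,\\
 -\io h\Delta h\,\dv V&=\io|\na h|^2\dv V-\frac12\io h^2\Delta\dv V,\\
 \io h^{-k}(V\cdot\na h+h\dv V)&=\frac k{k-1}\io h^{1-k}\dv V.\qedhere
\end{align*}
\end{proof}

We insert a multiplier of the kind introduced by Morawetz \cite{morawetz} for wave equations.

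\begin{lemma}\label{lem:psi}
If $\calF(h)\le0$ and $\calD(h)\le N^{3/2}$, then $\norm[L^\infty(\Om)]{\na\psi}\le CN^{\frac5{24}}$.
\end{lemma}
\begin{proof}
From $\calF(h)\le0$ and $k\ge3$ we get $\io|\na h|^2\le N$. Nash's inequality, \eqref{condf} and H\"older's inequality then imply
\begin{equation}\label{eq:h2}
 \io h^2\le C(\norm{\na h}+1)\le CN^{\frac12},\qquad \io\frac{h^2}{f(h)}\le C\io(h^{-1}+h^2)\le CN^{\frac12}.
\end{equation}
Fix $r_0>0$ such that discs of radius $2r_0$ are embedded in $\Om$. Let $x_0\in\Om$, and use it as the origin of coordinates. With a fixed $\chi\in C_c^\infty(B_{2r_0};[0,1])$ that equals $1$ on $B_{r_0}$, we put
\[
 r:=r_0\Big(\frac{N_*}N\Big)^{\frac16}\le r_0,\qquad V(x):=\chi(x)\frac{x}{\sqrt{|x|^2+r^2}} .
\]
In $B_{r_0}$, the matrix $DV$ is symmetric with the positive eigenvalues $(|x|^2+r^2)^{-1/2}$ and $r^2(|x|^2+r^2)^{-3/2}$. In $B_r$, both are at least $\frac1{3r}$. Outside $B_{r_0}$ we have $|DV|\le C$, and everywhere $|V|\le1$ and $|\Delta\dv V|\le Cr^{-3}$. Lemma \ref{lem:stress} and \eqref{eq:h2} therefore yield
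\[
 \frac1{3r}\int_{B_r}|\na h|^2\le CN+Cr^{-3}N^{\frac12}+C\calD(h)^{\frac12}N^{\frac14}\le CN .
\]
Thus $\int_{B_r}|\na h|^2\le CN^{5/6}$. By the Gagliardo--Nirenberg inequality, scaled to $B_r$,
\[
 \norm[L^3(B_r)]h\le C\norm[L^2(B_r)]{\na h}^{\frac23}\norm[L^1(\Om)]h^{\frac13}+Cr^{-\frac43}\norm[L^1(\Om)]h\le CN^{\frac5{18}} .
\]
The gradient of the Green's function of $\Om$ has mean zero and is bounded by $C/\operatorname{dist}(x,x_0)$. We split the representation of $\na\psi(x_0)$ at the radius $\rho:=r_0(N_*/N)^{5/24}\le r$ and obtain
\[
 |\na\psi(x_0)|\le C\io\frac{h(x)}{\operatorname{dist}(x,x_0)}\,dx\le\frac C\rho+C\rho^{\frac13}\norm[L^3(B_r)]h\le CN^{\frac5{24}}+CN^{-\frac5{72}+\frac5{18}}\le CN^{\frac5{24}}.\qedhere
\]
\end{proof}

The two testing procedures together give a superlinear inequality.

\begin{lemma}\label{lem:superlinear}
There is $c>0$ such that for all $\eps\in(0,1)$ and all $h\in\calP$ with $\calF(h)\le(1-\eps)^{1-k}\calF_*$,
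\[
 \calD(h)\ge c\,\eps^2|\calF(h)|^{\frac{13}{12}}.
\]
\end{lemma}
\begin{proof}
Since $0<-\calF(h)\le N$, it suffices to prove $\calD(h)\ge c\eps^2N^{13/12}$. If $\calD(h)>N^{3/2}$, this follows from $N\ge N_*$. Otherwise Lemmata \ref{lem:test} and \ref{lem:psi} and \eqref{eq:NX} give
\[
 \eps\hb X\le\io\na p\cdot\na\psi\le\calD(h)^{\frac12}\norm[L^\infty]{\na\psi}\Big(\io\frac1{f(h)}\Big)^{\frac12}\le C\calD(h)^{\frac12}N^{\frac5{24}}X^{\frac3{2k}}.
\]
Hence, by \eqref{eq:NX} again,
\[
 \calD(h)\ge c\eps^2X^{2-\frac3k}N^{-\frac5{12}}\ge c\eps^2N^{\frac{2k-3}{k-1}-\frac5{12}} .
\]
As $k\ge3$, we have $\frac{2k-3}{k-1}\ge\frac32$, so the last exponent is at least $\frac{13}{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rupture}]
If \eqref{defFstar} holds, there is $\eps\in(0,1)$ with $\calF(h_0)\le(1-\eps)^{1-k}\calF_*$. By Lemma \ref{lem:energy}, this inequality persists on $[0,\Tmax)$. Lemma \ref{lem:superlinear} then shows that $w:=-\calF>0$ satisfies $w'\ge c\eps^2w^{13/12}$, so that
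\[
 0<w(t)^{-\frac1{12}}\le w(0)^{-\frac1{12}}-\frac{c\eps^2}{12}\,t\qquad\text{for all }t\in[0,\Tmax).
\]
This is the asserted bound for $\Tmax$. In view of Theorem \ref{thm:regular}, the solution ruptures.
\end{proof}

\section{Constructing initial data of low energy. Proof of Theorem \ref{thm:dense}}

In \cite{lankeit}, the energy is lowered by adding a narrow peak to a given function. We dig a narrow hole instead. Because points have zero capacity in the plane, this costs arbitrarily little surface energy.

\begin{lemma}\label{lem:hole}
For every $h_0\in\calP$ there are $h_\eta\in\calP$ such that $h_\eta\to h_0$ in $H^1(\Om)$ and $\calF(h_\eta)\to-\infty$ as $\eta\searrow0$.
\end{lemma}
\begin{proof}
Let $\zeta\in C^\infty(\R;[0,1])$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. For small $\eta>0$, the function $\chi_\eta(x):=\zeta\big(\frac{\ln|x|}{\ln\eta}\big)$ extends to a smooth function on $\Om$ which equals $1$ on $B_{\eta^2}$ and vanishes outside $B_\eta$. It satisfies
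\[
 \io|\na\chi_\eta|^2\le\frac{C}{\ln^2\eta}\int_{\eta^2}^\eta\frac{dr}r=\frac C{|\ln\eta|}.
\]
We define $h_\eta:=c_\eta\big((1-\chi_\eta)h_0+\eta^3\chi_\eta\big)$, where $c_\eta>0$ is chosen such that $h_\eta\in\calP$. As $\chi_\eta\to0$ in $H^1(\Om)$, we have $c_\eta\to1$ and $h_\eta\to h_0$ in $H^1(\Om)$. Finally,
\[
 \io h_\eta^{1-k}\ge\pi\eta^4(c_\eta\eta^3)^{1-k}\ge c\,\eta^{-2}\to\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
For small $\eta$, Theorem \ref{thm:rupture} with $\eps=\frac12$ applies to the functions from Lemma \ref{lem:hole}. It gives rupture at a time $T_\eta\le C|\calF(h_\eta)|^{-1/12}$, which tends to $0$.
\end{proof}

\section{Films below the critical thickness. Proof of Theorem \ref{thm:generic}}

By Theorem \ref{thm:regular}, a solution can only avoid rupture by converging to a steady state. We will see that, under \eqref{spinodal}, all steady states are unstable. To conclude that few solutions converge, we follow a classical scheme for parabolic equations (cf.\ \cite[Chapters 6 and 7]{henry}), which combines an invariant cone with backward uniqueness. Let $Y_1$ denote the space of functions with mean zero in $H^1(\Om)$.

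\begin{lemma}\label{lem:unstable}
Assume \eqref{spinodal}, and let $h_*$ be a steady state. Then
\[
 Q(z):=\io|\na z|^2-k\io h_*^{-k-1}z^2
\]
is negative for at least one of the functions $\cos(\xi\cdot x)$ and $\sin(\xi\cdot x)$.
\end{lemma}
\begin{proof}
By Jensen's inequality, the sum of the two values is
\[
 |\xi|^2|\Om|-k\io h_*^{-k-1}\le|\Om|\big(|\xi|^2-k\hb^{-k-1}\big)<0.\qedhere
\]
\end{proof}

This instability restricts the directions in which two solutions near $h_*$ can differ.

\begin{lemma}\label{lem:cone}
Assume \eqref{spinodal}, and let $h_*$ be a steady state. There are $\rho>0$ and a continuous quadratic form $\Psi$ on $Y_1$, taking a positive value somewhere, with the following property. If $h_1,h_2$ are global solutions with data in $\calP$ and
\[
 \norm[C^3(\Om)]{h_i(\cdot,t)-h_*}\le\rho\qquad\text{for all }t\ge t_0\text{ and }i\in\{1,2\},
\]
then $\Psi\big(h_1(\cdot,t_0)-h_2(\cdot,t_0)\big)\le0$.
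\end{lemma}
\begin{proof}
We write $f_*:=f(h_*)$ and $a_*:=-kh_*^{-k-1}$, and let $K$ be the inverse of $-\na\cdot(f_*\na\,\cdot\,)$ on functions with mean zero. On the elements of $H^{-1}(\Om)$ with mean zero, $\langle z,y\rangle_*:=\io zKy$ is an equivalent scalar product. The operator
\[
 Az:=-\na\cdot\big(f_*\na(-\Delta z+a_*z)\big),\qquad z\in H^3(\Om)\cap Y_1,
\]
is self-adjoint with respect to it, has compact resolvent, and satisfies $\langle Az,z\rangle_*=Q(z)$. By Lemma \ref{lem:unstable}, its lowest eigenvalue $-\mu$ is negative. We choose $\kappa\in(0,\mu)$ such that $-\kappa$ is not an eigenvalue. Then
\begin{equation}\label{eq:gap}
 \norm[H^3]z\le C\norm[*]{(A+\kappa)z},
\end{equation}
and $\Psi(z):=-Q(z)-\kappa\norm[*]z^2$ is positive on eigenfunctions belonging to $-\mu$.

Let $z:=h_1-h_2$ and $a:=-k\int_0^1(h_2+sz)^{-k-1}ds$, and let $p_2$ be the pressure of $h_2$. Then $z_t+Az=\na\cdot R$ with
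\[
 R=(f(h_1)-f_*)\na(-\Delta z+az)+f_*\na\big((a-a_*)z\big)+(f(h_1)-f(h_2))\na p_2 .
\]
The pressure of $h_*$ is constant, so $|\na p_2|\le C\rho$, and we find $\norm R\le C\rho\norm[H^3]z$ for $t\ge t_0$. If $\rho$ is small, \eqref{eq:gap} thus ensures $\norm[*]{\na\cdot R}\le\norm[*]{(A+\kappa)z}$. It follows that
\[
 \frac d{dt}\Psi(z)=-2\langle(A+\kappa)z,z_t\rangle_*=2\kappa\Psi(z)+2\norm[*]{(A+\kappa)z}^2-2\langle(A+\kappa)z,\na\cdot R\rangle_*\ge2\kappa\Psi(z).
\]
Since $\Psi(z)$ is bounded on $[t_0,\infty)$, it cannot be positive at $t_0$.
\end{proof}

On the other hand, perturbations of the initial data reach a dense set of directions.

\begin{lemma}\label{lem:range}
Let $h_0\in\calP$ and $T\in(0,\Tmax)$. As $\varphi$ ranges over the smooth functions with mean zero, the values $z(\cdot,T)$ of the solutions of \eqref{eq:lin} form a dense subset of $Y_1$.
\end{lemma}
\begin{proof}
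Otherwise some nonconstant $y_T\in H^{-1}(\Om)$ annihilates all these values. Let $y\in C^0([0,T];H^{-1}(\Om))$ solve the adjoint problem
\[
 -y_t=(-\Delta-kh^{-k-1})\,\na\cdot(f(h)\na y)-f'(h)\na p\cdot\na y,\qquad y(\cdot,T)=y_T .
\]
It is smooth for $t<T$, and $\langle y,z\rangle$ is independent of $t$. Hence $y(\cdot,0)$ annihilates all functions with mean zero and is a constant. Constants solve the adjoint equation, so we may assume $y(\cdot,0)=0$.

With $g:=f(h)$, the right-hand side of the adjoint equation equals $-g\Delta^2y-3\na g\cdot\na\Delta y$, up to terms of order at most two. For $Y:=g^{1/4}y$ and $\tau:=T-t$, we therefore obtain
\[
 \norm{Y_\tau+\Delta(g\Delta Y)}\le C\norm[H^2]Y\quad\text{for }\tau\in(0,T],\qquad Y|_{\tau=T}=0 .
\]
Here $\Delta(g\Delta\,\cdot\,)$ is given by a symmetric form on $H^2(\Om)$ that is smooth in time and coercive up to an $L^2$-term. For such inequalities, the backward uniqueness theorem of Lions and Malgrange \cite{lions_malgrange} (see also \cite{bardos_tartar}) states that $Y\equiv0$. Thus $y_T=0$, a contradiction.
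\end{proof}

For one-dimensional profiles, the estimates of Section \ref{sec:energy} also exclude rupture at infinite time.

\begin{lemma}\label{lem:1d}
If $h_0\in\calP_\xi$ and $\Tmax=\infty$, then the solution does not rupture.
\end{lemma}
\begin{proof}
By uniqueness and translation invariance, $h(\cdot,t)\in\calP_\xi$ for all $t$. Theorem \ref{thm:rupture} shows that $\calF(t)\ge\calF_*$ for all $t$, so $\int_0^\infty\calD<\infty$.

Let $t_0$ be any time with $\calD(t_0)\le1$; the following constants do not depend on it. Since $\psi$ is a function of one variable, $\norm[L^\infty]{\na\psi}\le C\norm[L^1]{h-\hb}\le C$. Lemma \ref{lem:test} with $\eps=\frac12$ and \eqref{eq:NX} give $\frac12\hb X\le C+CX^{1/2}$. Thus $X$, $N$ and $\norm{\na h}$ are bounded at $t_0$. In one variable, this bounds the $C^{1/2}$-norm of $h(\cdot,t_0)$, so that $X\ge c\,(\min h(\cdot,t_0))^{2-k}$. Hence $h(\cdot,t_0)\ge2\delta$ with some $\delta>0$ independent of $t_0$.

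As long as $h\ge\delta$ after $t_0$, Lemma \ref{lem:H2} bounds $h$ in $H^2(\Om)$, and then $\norm[H^{-1}]{h_t}\le C\calD^{1/2}$. By interpolation,
\[
 \norm[L^\infty]{h(\cdot,t)-h(\cdot,t_0)}\le C\norm[H^{-1}]{h(\cdot,t)-h(\cdot,t_0)}^{\frac16}\le C(t-t_0)^{\frac1{12}}.
\]
We conclude that $h\ge\delta$ on $[t_0,t_0+\tau]$, with $\tau>0$ independent of $t_0$. Because $\calD$ is integrable, $(t-\tau,t)$ contains such a time $t_0$ for every large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(i) Since $C^3(\Om)$ is separable, there are countably many steady states $h_*^i$, with associated $\rho_i$ and $\Psi_i$ from Lemma \ref{lem:cone}, such that the open $C^3$-balls of radius $\rho_i$ around $h_*^i$ cover all steady states. For $j\in\N$, let
\[
 \mathcal A_{ij}:=\Big\{h_0\in\calP\ \Big|\ \Tmax=\infty,\ h\ge\tfrac1j\text{ in }\Om\times[0,\infty),\ \norm[C^3]{h(\cdot,t)-h_*^i}\le\rho_i\text{ for all }t\ge j\Big\}.
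\]
By Theorem \ref{thm:regular}, every $h_0$ whose solution does not rupture lies in one of these sets. Each of them is closed in $\calP$. Indeed, by Lemma \ref{lem:locex} the inequalities pass to the solution emanating from a limit of data, which is then global by Theorem \ref{thm:regular}.

Suppose that $h_0$ is an interior point of $\mathcal A_{ij}$, and let $\varphi$ be smooth with mean zero. For small $s\neq0$, Lemma \ref{lem:cone} gives
\[
 \Psi_i\Big(\frac{h^s(\cdot,j)-h(\cdot,j)}s\Big)\le0 .
\]
Letting $s\to0$, we find $\Psi_i(z(\cdot,j))\le0$ for the solution $z$ of \eqref{eq:lin}. By Lemma \ref{lem:range}, $\Psi_i\le0$ on all of $Y_1$, which is false. Hence every $\mathcal A_{ij}$ is nowhere dense.

(ii) The functions of $\xi\cdot x$ form a closed subspace that is invariant under \eqref{eq:system}. For solutions and steady states in $\calP_\xi$, it is also invariant under \eqref{eq:lin}, its adjoint, and the operators $K$ and $A$. Moreover, it contains the two test functions of Lemma \ref{lem:unstable}. The proofs of Lemmata \ref{lem:cone} and \ref{lem:range} and of part (i) therefore apply within this subspace. So all data outside a meagre subset of $\calP_\xi$ lead to rupture, which by Lemma \ref{lem:1d} occurs in finite time.

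Finally, $\calP_\xi$ is an open subset of a closed affine subspace of $C^\infty(\Om)$ and hence a Baire space. The data found in (ii) are thus dense in $\calP_\xi$, which contains the flat film.
\end{proof}

\end{document}
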